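\documentclass[12pt]{article}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\lk}{\leftrightarrow}
\newcommand{\card}[1]{\left|#1\right|}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Strongly regular graphs cannot have many automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A regular graph is {\em strongly regular} if the number of common neighbors of two vertices depends only on whether they are adjacent. Disjoint unions of equal cliques, the line graphs of $K_v$ and $K_{v,v}$, and the complements of these graphs are strongly regular and have huge automorphism groups. Babai conjectured that every other strongly regular graph on $n$ vertices has at most $\exp((\log n)^{O(1)})$ automorphisms.

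We prove this conjecture. The best general bound known to us before was $\exp(\tilde O(n^{9/37}))$.

By a theorem of Pyber, it is enough to bound abelian groups of automorphisms. We regard such a group as a code with one coordinate for each orbit, and show that the code obeys a dense system of local constraints. We then adapt the argument of Dinur and Kaufman on dense locally testable codes: a few random coordinates are fixed, and their values are propagated through the constraints.
\end{abstract}

\section{Introduction}

A graph $\Gamma$ on $n$ vertices is {\em strongly regular} with parameters $(n,k,\lambda,\mu)$ if it is $k$-regular, adjacent vertices have $\lambda$ common neighbors, and distinct non-adjacent vertices have $\mu$ common neighbors. It is {\em trivial} if it or its complement is a disjoint union of cliques. It is {\em graphic} if it or its complement is the line graph of $K_v$ or of $K_{v,v}$. Trivial and graphic graphs have at least $\lfloor\sqrt n\rfloor!$ automorphisms.

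How symmetric can the remaining graphs be? The question grew out of the study of primitive permutation groups and of graph isomorphism. Babai~\cite{Bab80} proved the bound $\exp(\tilde O(n^{1/2}))$, where $\tilde O$ hides powers of $\log n$. The exponent was lowered to $1/3$ by Spielman~\cite{Spi} and to $9/37$ by Chen, Sun and Teng~\cite{CST}. Babai~\cite{Bab14,Bab15} conjectured that the true bound is quasi-polynomial, and proved this when the automorphism group is primitive.

\paragraph{Automorphisms as codewords.}
Let $H$ be an abelian group of automorphisms. All vertices of an orbit $O$ have the same stabilizer, which we denote by $H_O$. The map $h\mapsto (hH_O)_O$ therefore turns $H$ into a code with one coordinate per orbit, and bounding $\card H$ means bounding the size of this code.

Dinur and Kaufman~\cite{DK} bound the size of a code with dense local constraints by constructing a small set of coordinates that determines the codeword. They add random coordinates in rounds and let the constraints spread the resulting information. A second moment estimate shows that each round makes progress. We follow the same plan, and measure progress as follows.

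\begin{definition}[Splitting, base]
Let $H$ be a group of automorphisms and $S$ a set of vertices. Write $H_S$ for the pointwise stabilizer of $S$, and $Hu$ for the orbit of a vertex $u$. The set $S$ {\em splits} $u$ if $H_Su\ne Hu$. It is a {\em base} for $H$ if $H_S$ is trivial, in which case $\card H\le n^{\card S}$.
\end{definition}

Unlike in~\cite{DK}, the constraints are not given in advance. We show that either one vertex already splits many others, or the orbits have a rigid structure. In the second case a coordinate is determined, up to polylogarithmically many options, by three typical neighboring coordinates. These constraints are just dense enough for propagation to succeed.

\subsection{Our results}

We treat two regimes separately. They are divided by a large absolute constant $C_0$, which is chosen in Section~\ref{sec:many}. Logarithms are in base $2$.

\begin{theorem}\label{thm:few}
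Let $\Gamma$ be a non-trivial strongly regular graph with $k\le (n-1)/2$ and $\lambda^2<C_0k\mu$. Then $\log\card{\Aut(\Gamma)}=O(\log^{340}n)$.
\end{theorem}

\begin{theorem}\label{thm:many}
Let $\Gamma$ be a non-trivial, non-graphic strongly regular graph with $\lambda^2\ge C_0k\mu$. Then $\log\card{\Aut(\Gamma)}=O(\log^{2}n)$.
\end{theorem}

Passing to the complement preserves the automorphism group, so we may always assume $k\le(n-1)/2$. The two theorems thus give Babai's conjecture.

\begin{corollary}
Every non-trivial, non-graphic strongly regular graph on $n$ vertices has at most $\exp(O(\log^{340}n))$ automorphisms.
\end{corollary}

\paragraph{Improvements.}
We have not tried to optimize the exponent $340$. It cannot be lowered below $2$. We return to this, and to our use of the classification of finite simple groups, in Section~\ref{sec:improve}.

\paragraph{Related work.}
The new part of this paper is Theorem~\ref{thm:few}. Fixing random vertices of a strongly regular graph goes back to Babai~\cite{Bab80}, and looking at common neighbors of two fixed vertices to Spielman~\cite{Spi}. The argument that an automorphism moves many vertices is from~\cite{Bab14}. The isomorphism algorithms of~\cite{BCSTW,Bab16} use group theory to cope with large groups, and do not give a quasi-polynomial bound on their order.

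Theorem~\ref{thm:many} is a combination of known results. Its structural part, Lemma~\ref{lemma:geometry}, is an asymptotic form of the improvement of Neumaier's claw bound by Koolen, Lv, Markowsky and Park~\cite{KLMP}. We include a proof of the form we need.

\paragraph{Standard facts.}
Write $\Gamma(u)$ for the neighborhood of $u$ and $A$ for the adjacency matrix. A non-trivial strongly regular graph has $\mu\ge1$ and three eigenvalues $k>r>0>-m$, with
\begin{equation}\label{eq:param}
r-m=\lambda-\mu,\qquad rm=k-\mu,\qquad \mu(n-k-1)=k(k-\lambda-1);
\end{equation}
see~\cite{BVM}. Expanding the indicator of a set $X$ of $\alpha n>0$ vertices in eigenvectors gives
\begin{equation}\label{eq:mixing}
\alpha k-m\;\le\;\text{average degree of }\Gamma[X]\;\le\;\alpha k+r .
\end{equation}

\section{Graphs with few triangles cannot have many automorphisms}\label{sec:few}

This section is devoted to the first theorem.\\

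\noindent{\bf Theorem~\ref{thm:few}.~}{\em
Let $\Gamma$ be a non-trivial strongly regular graph with $k\le (n-1)/2$ and $\lambda^2<C_0k\mu$. Then $\log\card{\Aut(\Gamma)}=O(\log^{340}n)$.}\\

We use two published results.
\begin{itemize}
\item (Babai~\cite{Bab80}.) If $\Gamma$ is non-trivial and $k\le(n-1)/2$, then $\Aut(\Gamma)$ has a base of size $O(\frac nk\log n)$.
\item (Pyber~\cite{Pyb}.) There is an absolute $\varepsilon>0$ such that every finite group $G$ has an abelian subgroup of order at least $2^{\varepsilon\sqrt{\log\card G}}$.
\end{itemize}
We may assume that $n$ is larger than any given absolute constant. Put
\[
L=\lceil\log n\rceil,\qquad \Lambda=L^4,\qquad t=\frac{k}{\max(\lambda,\mu)} .
\]
Any two vertices have at most $k/t$ common neighbors. By~\eqref{eq:param} we have $\mu\le 3k^2/n$, and the hypothesis gives $k/\mu\le C_0t^2$. Hence
\begin{equation}\label{eq:basic}
\mu\le \frac{3k^2}{n},\qquad \frac nk\le 3C_0t^2 .
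\end{equation}
If $t<\Lambda^{25}$, Babai's bound gives $\log\card{\Aut(\Gamma)}=O(L^{202})$. So from now on
\[
t\ge\Lambda^{25}.
\]
Now~\eqref{eq:param} gives $\mu\ge k^2/(2n)$. It also gives $\max(r,m)\le k/t+\sqrt k$. As $t\le k$, we get
\begin{equation}\label{eq:small}
\frac kn\le\frac2t,\qquad \max(r,m)\le\frac k\Lambda .
\end{equation}

Everything rests on the following lemma.

\begin{lemma}\label{lemma:split}
For every non-trivial abelian $H\le\Aut(\Gamma)$, some set of at most $\Lambda^{21}$ vertices splits at least $n/\Lambda^{21}$ vertices.
\end{lemma}

We first derive the theorem from it.

\begin{proof}(of theorem)
For an abelian $H\le \Aut(\Gamma)$ let $\Phi(H)=\frac1n\sum_u\log\card{Hu}$, so that $0\le\Phi(H)\le L$. Since $H$ is abelian, $\card{H_Su}$ divides $\card{Hu}$. So splitting a vertex at least halves its orbit, and the set $S$ from Lemma~\ref{lemma:split} satisfies $\Phi(H_S)\le\Phi(H)-\Lambda^{-21}$.

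Replace $H$ by $H_S$ and repeat. The group becomes trivial within $L\Lambda^{21}$ repetitions. Thus $H$ has a base of size at most $L\Lambda^{42}$, and $\log\card H\le L^{170}$. This holds for every abelian subgroup, so Pyber's theorem gives $\log\card{\Aut(\Gamma)}\le\varepsilon^{-2}L^{340}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lemma:split}}

Let $1\ne h\in H$. If $h$ moves $u$, then every fixed neighbor of $u$ is also adjacent to $hu$. So the set of moved vertices induces minimum degree at least $k-k/t$. By~\eqref{eq:mixing} and~\eqref{eq:small} it has at least $n/2$ vertices.

Consequently there is $N\ge2$ such that the set $X$ of vertices with orbit size in $[N,2N)$ has density at least $1/(2L)$. By~\eqref{eq:mixing}, $X$ spans at least $nk/(8L^2)$ ordered edges.

For orbits $O,P$, not necessarily distinct, define the density
\[
\sigma(O,P)=\frac{\card{\Gamma(x)\cap O}}{\card O}=\frac{\card{\Gamma(u)\cap P}}{\card P}\qquad(u\in O,\ x\in P).
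\]
It does not depend on $u$ or $x$. Call an ordered edge $(u,x)$ inside $X$ {\em thin} if $\Gamma(x)\cap Hu=\{u\}$. This is a property of the two orbits.

\paragraph{Case 1: at least $nk/\Lambda$ ordered edges are thin.}
By Cauchy--Schwarz there are at least $nk^2/\Lambda^2$ triples $(u,x,y)$ with $(u,x)$ and $(u,y)$ both thin. In at most $nk(k/t+1)$ of them, $x$ and $y$ are equal or adjacent. Any other pair $(x,y)$ occurs in at most $\mu$ triples. By~\eqref{eq:basic}, at least $n^2/(6\Lambda^2)$ pairs occur.

For such a pair, $H_x$ and $H_y$ both fix $u$. Since $u$ is not fixed by $H$, we have $H_xH_y\ne H$, which says that $\{x\}$ splits $y$. Some $x$ therefore splits at least $n/(6\Lambda^2)$ vertices.\\

If we are not in Case 1, discard the edges that are thin in either direction. Sort the others into at most $2L$ classes, according to the dyadic range of the density between the orbits of their endpoints. Some class, with densities in $[p,2p)$, contains at least $2nk/\Lambda$ ordered edges. Call these edges {\em selected}. Being selected is symmetric and depends only on the two orbits.

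\paragraph{Case 2: $p\le\Lambda^{20}k/n$.}
At least $(2nk/\Lambda)/(2p)\ge n^2/\Lambda^{21}$ ordered pairs of vertices $(u,x)$ have their orbits joined by selected edges. By~\eqref{eq:small}, $2p<1$. So for each such pair, $\Gamma(x)\cap Hu$ is a non-empty proper subset of $Hu$. It is invariant under $H_x$, and hence $\{x\}$ splits $u$. Some $x$ splits at least $n/\Lambda^{21}$ vertices.

\paragraph{Case 3: $p>\Lambda^{20}k/n$.}
The selected edges form a graph of average degree at least $2k/\Lambda$. Let $Y$ be the largest vertex set on which this graph has minimum degree at least $k/\Lambda$. It is non-empty and $H$-invariant.

For the rest of this section, ``orbit'' means an orbit contained in $Y$. Orbits $O,P$ are {\em linked}, written $O\lk P$, if selected edges join them. In that case
\begin{equation}\label{eq:trace}
\max(2,pN)\le\card{\Gamma(x)\cap O}<4pN\qquad\text{for all }x\in P .
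\end{equation}
Set
\[
D=\frac{k}{pN},\qquad M=\frac nN,\qquad q=\frac DM=\frac{k}{np}<\Lambda^{-20}.
\]
There are at most $M$ orbits. By~\eqref{eq:trace}, each is linked to at least $D/(4\Lambda)$ and at most $D$ orbits.

\begin{lemma}\label{lemma:core}
Every orbit satisfies $\sigma(O,O)\ge tp/(8\Lambda)$, and no orbit is linked to itself. Moreover
\[
p\le \frac{8\Lambda}t,\qquad qt\ge\Lambda^{-2},\qquad \lambda=\frac kt,\qquad m\le2t .
\]
\end{lemma}

The local constraints of our code are the following.

\begin{definition}
Let $O\lk P$. An ordered pair $(P_1,P_2)$ of orbits linked to $O$ is {\em good for $(O,P)$} if $\card{(H_P\cap H_{P_1}\cap H_{P_2})u}\le\Lambda^2$ for $u\in O$.
\end{definition}

\begin{lemma}\label{lemma:good}
Whenever $O\lk P$, at least $D^2/(32\Lambda^2)$ pairs are good for $(O,P)$.
\end{lemma}

The splitting set is built by the algorithm in Figure~\ref{fig:alg}. It maintains a set $S_j$ of vertices and a set $\B_j$ of orbits. Each orbit of $\B_j$ has a {\em parent}, which is an orbit linked to it.

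\begin{figure}[h]
\centering\fbox{\begin{minipage}{0.93\textwidth}
\begin{enumerate}
\item[0.] {\bf Start:} Pick an orbit $P_0$ and let $S_0$ consist of one of its vertices. Let $\B_0$ be the set of orbits linked to $P_0$, each with parent $P_0$. Set $j=0$.
\item {\bf Test:} If $\card{\B_j}\ge M/\Lambda^{10}$, output $S_j$ and stop.
\item {\bf Seed:} Make $2s$ independent draws, where $s=\Lambda^{20}$, and group them into $s$ ordered pairs. A draw gives each orbit with probability $1/M$, and nothing with the remaining probability. Form $S_{j+1}$ by adding to $S_j$ one vertex from each drawn orbit.
\item {\bf Propagate:} Call $O\in\B_j$ {\em resolved} if some drawn pair is good for $O$ and its parent. Let $\B_{j+1}$ be the set of orbits linked to a resolved orbit, and give each of them such a resolved orbit as its new parent. Increase $j$ by one and return to step 1.
\end{enumerate}
\end{minipage}}
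\caption{\label{fig:alg}Building a splitting set}
\end{figure}

\begin{lemma}\label{lemma:growth}
In each round, some outcome of the draws gives
\[
\card{\B_{j+1}}\ge\min\bigl(M/\Lambda^{10},\ \Lambda^{10}\card{\B_j}\bigr).
\]
\end{lemma}

The three lemmas are proved in the next subsections. Granting them, we finish Case 3.

Use the outcome of Lemma~\ref{lemma:growth} in every round, and write $H^j=H_{S_j}$. We show by induction that $H^j$ has orbits of size at most $\Lambda^{2j}$ on the parent of every member of $\B_j$. For $j=0$ this holds because $H^0=H_{P_0}$.

Let $O\in\B_j$ be resolved, with parent $P$ and good pair $(P_1,P_2)$. By the induction hypothesis, $H^{j+1}\cap H_P$ has index at most $\Lambda^{2j}$ in $H^{j+1}$. This subgroup lies in $H_P\cap H_{P_1}\cap H_{P_2}$. So $H^{j+1}$ has orbits of size at most $\Lambda^{2j+2}$ on $O$, completing the induction.

By Lemma~\ref{lemma:core}, $\card{\B_0}\ge qM/(4\Lambda)\ge M/(4\Lambda^3t)$. Until the algorithm stops, this size is multiplied by at least $\Lambda^{10}$ in each round. So it stops at some $j$ with $\Lambda^{10(j-1)}\le t$. In particular $j\le L$ and $\Lambda^{2j}\le\Lambda^2t^{1/5}$.

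Let $u\in O\in\B_j$, let $P$ be the parent of $O$, and let $v\in P$ be adjacent to $u$. Since $H_Pu\subseteq\Gamma(v)\cap O$,
\[
\card{H^ju}\le\Lambda^{2j}\card{H_Pu}\le\Lambda^2t^{1/5}\cdot2p\card O\le16\Lambda^3t^{-4/5}\card O<\card O .
\]
Thus $S_j$ splits at least $N\card{\B_j}\ge n/\Lambda^{10}$ vertices. Its size is at most $1+2sL\le\Lambda^{21}$. \qed

\subsection{Proof of Lemma~\ref{lemma:core}}

Fix $u\in O$. By a {\em random neighbor} of $u$ we mean a vertex $x$ chosen uniformly among the at least $k/\Lambda$ vertices of $Y$ joined to $u$ by selected edges. For every $u'\ne u$,
\begin{equation}\label{eq:prob}
\Pr[x\in\Gamma(u')]\le\frac\Lambda t,\qquad\text{and}\qquad
\Pr[x\in\Gamma(u')]\le\frac{3\Lambda k}{n}\ \text{ if }u'\notin\Gamma(u).
\end{equation}
Write $T_x=\Gamma(x)\cap O$. The second bound and the hypothesis of Case 3 give
\begin{equation}\label{eq:clique}
\E\card{T_x\setminus(\Gamma(u)\cup\{u\})}\le 2N\cdot\frac{3\Lambda k}n\le6\Lambda^{-19}pN .
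\end{equation}
On the other hand, $\card{T_x}-1\ge pN/2$ by~\eqref{eq:trace}. Therefore
\[
\frac{pN}4\le\E\card{T_x\cap\Gamma(u)}\le\frac\Lambda t\,\sigma(O,O)\cdot 2N ,
\]
that is, $\sigma(O,O)\ge tp/(8\Lambda)$. This exceeds $2p$, so $O$ is not linked to itself. As densities are at most $1$, it also gives $p\le8\Lambda/t$. With~\eqref{eq:basic} we obtain
\[
qt=\frac{kt}{np}\ge\frac{1}{24C_0\Lambda}\ge\Lambda^{-2}.
\]
Finally, $k/n<\Lambda^{-20}p\le8\Lambda^{-19}/t$, so $\mu\le3k^2/n<k/(2t)$. Hence $\lambda=k/t>2\mu$. By~\eqref{eq:param}, $r\ge\lambda/2$ and $m\le k/r\le2t$. \qed

\subsection{Proof of Lemma~\ref{lemma:good}}

Fix adjacent vertices $u\in O$ and $v\in P$. Let $x,y$ be independent random neighbors of $u$, and put
\[
Q=(H_P\cap H_x)u .
\]
The main step shows that a large $Q$ would force an eigenvalue below $-m$.

\begin{claim}\label{claim:Q}
With probability at least $0.9$, we have $\card Q\le16t$.
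\end{claim}

\begin{proof}
Let $T_v=\Gamma(v)\cap O$. By~\eqref{eq:trace} and~\eqref{eq:prob}, the expected size of $(T_x\cap T_v)\setminus\{u\}$ is at most $4\Lambda pN/t$. Combine this with~\eqref{eq:clique}, the bound $\card{T_x}\ge pN$ and Markov's inequality. With probability at least $0.9$, at most $\card{T_x}/10$ elements of $T_x\setminus\{u\}$ lie in $T_v$ or outside $\Gamma(u)$. Fix such an $x$, and suppose that $\card Q>16t$.

Identify $O$ with the abelian group $H/H_O$, with $u$ as its zero. Then $\Gamma[O]$ is a Cayley graph and $Q$ is a subgroup. Both $T_x$ and $T_v$ are unions of cosets of $Q$, and both contain $Q$.

Since $\card{T_x}\ge\card Q>16t$, fewer than a quarter of the elements of $T_x$ lie in $T_v$ or outside $\Gamma(u)$. The same then holds for some coset $Q'\subseteq T_x$. This coset is not contained in $T_v$, so it is disjoint from $T_v$ and from $Q$. The vertex $u$ has at least $\frac34\card Q$ neighbors in $Q'$, and by translation so does every vertex of $Q$.

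Now let $R=H_Ov\subseteq P$. It is disjoint from $O$ by Lemma~\ref{lemma:core}. Since $H_O$ fixes $O$ pointwise, every vertex of $R$ has neighborhood $T_v$ in $O$. So $R$ is completely joined to $Q$ and has no edge to $Q'$. Also
\[
\card R=\frac{\card P}{[H:H_OH_P]}\ge\frac{\card O}{2[H:H_OH_P]}=\frac{\card{H_Pu}}2\ge\frac{\card Q}2 .
\]
Consider the vector $z=\one_Q-\one_{Q'}-\frac{\card Q}{\card R}\one_R$. It satisfies $\|z\|^2\le4\card Q$. In $z^{\top}Az$, each of the three sets $Q,Q',R$ contributes at most $\card Q^2$ through its internal edges. The edges between $Q$ and $Q'$ contribute at most $-\frac32\card Q^2$, and those between $Q$ and $R$ contribute $-2\card Q^2$. Thus $z^{\top}Az\le-\card Q^2/2$, and
\[
m\ge\card Q/8>2t,
\]
contrary to Lemma~\ref{lemma:core}.
\end{proof}

Condition on an $x$ with $\card Q\le16t$. We have $(H_P\cap H_x\cap H_y)u\subseteq Q\cap\Gamma(y)$, and by~\eqref{eq:prob} the last set has expected size at most $1+16\Lambda$. So its size is at most $\Lambda^2$ with probability at least $0.9$.

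Altogether, $(Hx,Hy)$ is good for $(O,P)$ with probability at least $1/2$. By~\eqref{eq:trace}, a random neighbor falls in any one orbit with probability at most $4\Lambda/D$. Hence there are at least $\frac12(D/4\Lambda)^2$ good pairs. \qed

\subsection{Proof of Lemma~\ref{lemma:growth}}

Let $\kappa(O,O')$ be the number of orbits linked to both $O$ and $O'$. In a random graph with $M$ vertices and degree $D$, this would be about $Dq$. The difficulty comes from pairs for which it is much larger. They play the role that coordinates of high multiplicity play in~\cite{DK}.

Call $(O,O')$ {\em heavy} if $\sigma(O,O')\ge32p$. By Lemma~\ref{lemma:core}, $(O,O)$ is always heavy. Define
\[
e(O,O')=\frac{8\Lambda D}{tp}\,\sigma(O,O')\ \text{ for heavy pairs},\qquad e(O,O')=0\ \text{ otherwise}.
\]

\begin{claim}\label{claim:heavy}
For every orbit $O$:
\begin{enumerate}
\item[(a)] $\kappa(O,O')\le\Lambda^3Dq+e(O,O')$ for all $O'$;
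\item[(b)] $\sum_{O'}e(O,O')\le8\Lambda D^2/t$;
\item[(c)] $\sum_{O'\lk W}e(O,O')\le32\Lambda D^2q/t$ for every $W\lk O$.
\end{enumerate}
\end{claim}

\begin{proof}
(a) If $O'=O$, then $e(O,O)\ge D\ge\kappa(O,O)$ by Lemma~\ref{lemma:core}. Otherwise choose $u\in O$ and $u'\in O'$ uniformly and independently. In each orbit linked to both, they have on average at least $Np^2$ common neighbors. In total they have on average at most $\mu+\lambda\sigma(O,O')$. Hence
\[
\kappa(O,O')\le\frac{\mu+\lambda\sigma(O,O')}{Np^2}\le3Dq+\frac{D}{tp}\,\sigma(O,O').
\]
For a heavy pair the last term is at most $e(O,O')$. For any other pair it is at most $32D/t\le32\Lambda^2Dq$.

(b) Counting the neighbors of one vertex of $O$ gives $\sum_{O'}\sigma(O,O')\le k/N=Dp$.

(c) Fix $u\in O$ and choose $w\in W$ uniformly. Note that $w\ne u$, because $W\ne O$. Let $O'\lk W$ with $(O,O')$ heavy. Then
\[
\E\card{\Gamma(u)\cap\Gamma(w)\cap O'}=\card{\Gamma(u)\cap O'}\,\sigma(O',W)\ge Np\,\sigma(O,O').
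\]
The event $w\in\Gamma(u)$ has probability less than $2p$. By~\eqref{eq:trace}, it contributes at most $8p^2N\le\frac14Np\,\sigma(O,O')$ to this expectation. When $w\notin\Gamma(u)$, the two vertices have only $\mu$ common neighbors in the whole graph. Summing over all such $O'$, we get
\[
\sum_{O'}\sigma(O,O')\le\frac{4\mu}{3Np}\le4Dqp ,
\]
which is (c).
\end{proof}

Write $\B=\B_j$ and fix $O\in\B$. Parts (a) and (b) give
\begin{equation}\label{eq:first}
\sum_{O'\in\B}\kappa(O,O')\le\Lambda^3Dq\card\B+\frac{8\Lambda D^2}t .
\end{equation}
If $\kappa(O,O')>2\Lambda^3Dq$, then $\kappa(O,O')\le2e(O,O')$ by (a). Also $\kappa(O,O')\le D$ always, and by (c),
\[
\sum_{O'}\kappa(O,O')\,e(O,O')=\sum_{W\lk O}\ \sum_{O'\lk W}e(O,O')\le\frac{32\Lambda D^3q}t .
\]
It follows that
\begin{equation}\label{eq:third}
\sum_{O'\in\B}\kappa(O,O')^3\le8\Lambda^9D^3q^3\card\B+\frac{64\Lambda D^4q}t .
\end{equation}

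Let $I_{i,O}$ indicate that the $i$th drawn pair is good for $O$ and its parent. For an orbit $W$ put
\[
c(W)=\sum_{i=1}^s\ \sum_{O\in\B,\ O\lk W}I_{i,O}.
\]
Then $\B_{j+1}$ is the support of $c$. By Lemma~\ref{lemma:good},
\[
\E\sum_Wc(W)\ge s\card\B\cdot\frac D{4\Lambda}\cdot\frac{D^2}{32\Lambda^2M^2}=\frac{s\card\B Dq^2}{2^7\Lambda^3}.
\]
Both members of a good pair for $O$ are linked to $O$. So $\E[I_{i,O}I_{i,O'}]\le(\kappa(O,O')/M)^2$, while $\E[I_{i,O}I_{i',O'}]\le q^4$ for $i\ne i'$. Using~\eqref{eq:first}, \eqref{eq:third}, $s=\Lambda^{20}$ and $sq\le1$, we find
\begin{align*}
\E\sum_Wc(W)^2
&\le\sum_{O,O'\in\B}\left(\frac{sq^2}{D^2}\,\kappa(O,O')^3+s^2q^4\,\kappa(O,O')\right)\\
&\le 2\Lambda^3s^2Dq^5\card\B^2+\frac{72\Lambda sD^2q^3}{t}\card\B .
\end{align*}
Now apply Cauchy--Schwarz jointly over the draws and over $W$:
\[
\E\card{\B_{j+1}}\ge\frac{\bigl(\E\sum_Wc(W)\bigr)^2}{\E\sum_Wc(W)^2}
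\ge\frac1{2^{15}\Lambda^6}\min\left(\frac M{2\Lambda^3},\ \frac{s\,qt\card\B}{72\Lambda}\right).
\]
Since $qt\ge\Lambda^{-2}$ and $\Lambda$ is large, the right-hand side is at least $\min(M/\Lambda^{10},\Lambda^{10}\card\B)$. Some outcome attains the expectation. \qed

\section{Graphs with many triangles cannot have many automorphisms}\label{sec:many}

We turn to the second regime.\\

\noindent{\bf Theorem~\ref{thm:many}.~}{\em
Let $\Gamma$ be a non-trivial, non-graphic strongly regular graph with $\lambda^2\ge C_0k\mu$. Then $\log\card{\Aut(\Gamma)}=O(\log^{2}n)$.}\\

A {\em partial geometry} with parameters $(K,m,\alpha)$ has $K$ points on each line, $m$ lines through each point, and at most one line through any two points. In addition, a point outside a line is collinear with exactly $\alpha$ of its points. Necessarily $\alpha\le m$. We use the following known results.

\begin{itemize}
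\item (Metsch~\cite{Met}; see~\cite{BW16} for this form.) If $C_0$ is large enough and $\lambda^2\ge C_0k\mu$, then every edge lies in exactly one maximal clique with at least $0.99\lambda$ vertices. We call these cliques {\em lines}.
\item (Delsarte--Hoffman bound; see~\cite{BVM}.) A clique has at most $1+k/m$ vertices. If equality holds, every outside vertex has exactly $\mu/m$ neighbors in the clique.
\item (Neumaier~\cite{Neu}; see also~\cite{BVM}.) A partial geometry with $\alpha<K$ and $\alpha\le m-2$ satisfies $K-1\le(2\alpha-1)(m-\alpha)^2$.
\item (Babai--Wilmes~\cite{BW13}, Chen--Sun--Teng~\cite{CST13}.) A Steiner $2$-design with $b$ points and block size $m$, where $3\le m<b$, has $b^{O(\log b)}$ automorphisms.
\item (Miller~\cite{Mil}.) A Latin square of order $K$ has $K^{O(\log K)}$ autotopisms.
\end{itemize}
We fix $C_0\ge10^4$ large enough for the first of these.

\begin{lemma}\label{lemma:geometry}
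If $\lambda^2\ge C_0k\mu$, then there are fewer than $n$ lines, and they form a partial geometry with parameters $(1+k/m,\,m,\,\alpha)$, where $\alpha\in\{m-1,m\}$.
\end{lemma}

The theorem follows quickly.

\begin{proof}(of theorem)
The group $\Aut(\Gamma)$ permutes the lines. We have $m\ge2$, since $\Gamma$ is connected and not complete. If $m=2$, then $\Gamma$ is the line graph of $K_v$ or of $K_{v,v}$. So $m\ge3$, and the action on lines is faithful.

If $\alpha=m$, any two lines meet. The dual geometry is then a Steiner $2$-design with block size $m$ and fewer than $n$ points, and the bound of~\cite{BW13,CST13} applies.

If $\alpha=m-1$, the geometry is a net, whose lines fall into $m$ parallel classes. Any three classes define a Latin square of order $\sqrt n$. The subgroup preserving each of these three classes has index at most $m^3$ and acts faithfully by autotopisms. So Miller's bound applies.
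\end{proof}

\begin{proof}(of lemma)
The hypothesis and $k>\lambda$ give $\lambda\ge C_0\mu$. By~\eqref{eq:param}, $r\ge\lambda/2$ and $m\le2k/\lambda$. Hence
\begin{equation}\label{eq:mmu}
m\mu\le2\lambda/C_0 .
\end{equation}
It follows that $r=\lambda-\mu+m$ and $k/m=r+\mu/m$ both lie in $[0.999\lambda,1.001\lambda]$. Counting edges shows that the number $b$ of lines is at most $1.1\,nk/\lambda^2<n$.

Call a line {\em full} if it has $1+k/m$ vertices, and let $m_v$ be the number of lines through $v$. These lines partition $\Gamma(v)$. So $m_v\ge m$, with equality exactly when they are all full. Let $Z=\{v:m_v>m\}$. We show that $Z$ is empty.

Let $J$ be the vertex--line incidence matrix. Then
\[
JJ^{\top}=(A+mI)+\mathrm{diag}(m_v-m),
\]
and both summands are positive semidefinite. So every vector in the kernel of $J^{\top}$ vanishes on $Z$. This kernel has dimension at least $n-b$, whence $\card Z\le b<n$.

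In particular some vertex lies outside $Z$. Thus $m$ is an integer and a full line exists. By the Delsarte--Hoffman bound, $\mu/m$ is a positive integer. With~\eqref{eq:mmu} this gives $m^2\le2\lambda/C_0$.

Suppose that $v\in Z$. Summing over the lines $\ell$ through $v$,
\[
\sum_{\ell\ni v}\left(1+\frac km-\card\ell\right)=(m_v-m)\frac km\ge0.999\lambda .
\]
Each term is at most $0.02\lambda$, so at least ten of these lines are not full. All vertices of a line that is not full belong to $Z$. Hence $\Gamma[Z]$ has minimum degree at least $9\lambda$. But by~\eqref{eq:mixing} its average degree is at most
\[
r+\frac{kb}n\le r+\frac{1.1\,k^2}{\lambda^2}\le1.001\lambda+1.2\,m^2<2\lambda .
\]
This contradiction shows that $Z$ is empty.

All lines are therefore full, and they form a partial geometry with $\alpha=\mu/m$. If $\alpha\le m-2$, Neumaier's inequality and~\eqref{eq:mmu} give $k/m\le2m\mu\le4\lambda/C_0$. This is impossible, since $k/m\ge0.999\lambda$.
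\end{proof}

\section{How far the bound can be improved}\label{sec:improve}

\subsection{The exponent is at least two}

A polynomial bound is false, as the following standard example shows. Take the vertex set $\F_2^d\times\F_2^d$, and join $(a,b)$ to $(a',b')$ if $a=a'$, $b=b'$ or $a+b=a'+b'$. For $d\ge3$ this is a non-trivial, non-graphic strongly regular graph on $n=4^d$ vertices. The group $GL_d(\F_2)$ acts on it faithfully, so it has at least $2^{(\log n)^2/4-2}$ automorphisms. We do not know whether $n^{O(\log n)}$ is always an upper bound.

\subsection{Avoiding the classification}

The classification of finite simple groups enters only through Pyber's theorem. Our bound on abelian groups of automorphisms does not depend on it.

Commutativity is used throughout Section~\ref{sec:few}, most importantly in the fact that fixing a vertex fixes its whole orbit. For this reason we obtain a bound on the automorphism group, but no bound on the number of vertices that must be individualized before color refinement separates all vertices. Whether polylogarithmically many suffice for that purpose is not settled here.

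\end{document}
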